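# Mini-max values and the action spectrum on arbitrary closed symplectic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spectral invariants of every smooth Hamiltonian on every closed symplectic manifold belong to its action spectrum. Neither rationality of the symplectic form nor any condition on the periodic orbits is assumed. We also show that smoothness is needed. Class $C^2$ suffices when the period group has rank at most two, but in rank three there are counterexamples of class $C^k$ for every finite $k$.

**Contents**

§1. Introduction and the main results
§2. The action functional near the periodic orbits
§3. Filtered Floer homology
§4. Cancellation in the chain level
§5. Proof of the spectrality
§6. Failure of the spectrality in finite differentiability
§7. Remarks on the transversality

## §1. Introduction and the main results

A Hamiltonian $H$ on a closed symplectic manifold $(M^{2n},\omega)$ has a family of numerical invariants $\rho(H;a)$, indexed by the non-zero quantum cohomology classes. These *spectral invariants* were introduced by Viterbo [V] on $\mathbb R^{2n}$, by Schwarz [Sc] on symplectically aspherical manifolds, and by Oh [Oh1, Oh2] in general. They are mini-max values of the action functional. They are tied to the dynamics by the *spectrality axiom*, which asks that they be critical values.

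We recall the setting. Put
$$\Gamma=\pi_2(M)/(\ker\omega\cap\ker c_1),\qquad \Gamma_\omega=\omega(\Gamma)\subset\mathbb R,\qquad r=\operatorname{rank}\Gamma_\omega .$$
The manifold is *rational* if $r\le1$. Otherwise $\Gamma_\omega$ is dense. Let $\Omega_0(M)$ be the space of contractible loops and $\widetilde\Omega_0(M)$ its $\Gamma$-covering by capped loops $\widehat z=[z,w]$. The action functional is
$$\mathcal A_H([z,w])=-\int w^*\omega-\int_0^1H(t,z(t))\,dt .$$
We write $\operatorname{Per}(H)$ for the set of contractible one-periodic orbits. The *action spectrum* $\operatorname{Spec}(H)$ is the set of their actions with all possible cappings. The spectrality axiom reads
$$\rho(H;a)\in\operatorname{Spec}(H)\qquad\text{for all }0\ne a\in QH^*(M).\tag{1.1}$$

This axiom is the first item of Theorem I of [Oh1]. Section 6.1 of that paper announces it for $C^2$ Hamiltonians on all closed manifolds, but the passage to degenerate Hamiltonians is not established there. One approximates $H$ by nondegenerate $H_j$ and takes capped orbits that realize $\rho(H_j;a)$. The orbits subconverge. When $\Gamma_\omega$ is dense, however, convergence of the actions does not confine the cappings.

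The published version [Oh2] accordingly proves (1.1) for rational manifolds only. For *nondegenerate* Hamiltonians, (1.1) was proved by Oh [Oh3] on strongly semi-positive manifolds and by Usher [U1] on all closed manifolds. For degenerate Hamiltonians with *isolated* orbits, finite Floer complexes have been built from local Floer homology in [Sh], [Su], [BSWX]. To our knowledge the general case, explicitly left open in [Oh3], has remained open. We settle it.

Let $\Lambda$ be the Novikov ring of series $c=\sum_{A\in\Gamma}c_Aq^A$, $c_A\in\mathbb Q$, having finitely many non-zero terms with $\omega(A)$ below any given bound. Put $\nu(c)=\min\{\omega(A)\mid c_A\neq0\}$ and $QH^*(M)=H^*(M;\mathbb Q)\otimes\Lambda$.

**Theorem I (Spectrality).** *Let $(M,\omega)$ be any closed symplectic manifold and $H$ any smooth Hamiltonian. Then (1.1) holds. More precisely, there are a $\Lambda$-basis $a_1,\dots,a_B$ of $QH^*(M)$ and capped periodic orbits $\widehat z_1,\dots,\widehat z_B$ of $H$, not necessarily distinct, such that*
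$$\rho\Big(H;\sum_\mu c_\mu a_\mu\Big)=\max_\mu\big(\mathcal A_H(\widehat z_\mu)-\nu(c_\mu)\big).\tag{1.2}$$

The proof has two parts. In §2 we show that the action functional is single valued near $\operatorname{Per}(H)$, however wild this set may be. We combine Yomdin's quantitative Sard theorem [Y] with a lattice argument. The same argument shows that a smooth closed one-form is always exact near its zero set. This was proved in [FKLZ] for integral classes and for zero sets that are neighborhood retracts.

In §§3–5 we cancel all short arrows in the Floer complexes of the $H_j$. The remaining complexes have bounded rank, and their spectral numbers stabilize once the actions are replaced by their limits. The cancellation is the Gaussian elimination of algebraic Morse theory [Sk]. It is close in spirit to [UZ] and to the homological perturbation in [Sh], [Su], [BSWX]. Our task is to control the cappings during the cancellation without assuming that the orbits are isolated.

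The proof also applies in finite differentiability.

**Theorem II.** *Let $H$ be of class $C^k$, $k\ge2$. Then (1.1) holds if $r\le2$, and it holds for every $r$ if $k\ge 2nr+2$.*

It is natural to ask whether (1.1) holds for all $C^2$ Hamiltonians, as announced in [Oh1]. In §6 we show that it does not.

**Theorem III.** *There is a symplectic K3 surface $P$ with period group of rank three and with the following property. For every $k\ge2$ there are a $C^k$ Hamiltonian $H$ on $M=P\times T^{16k+24}$ and a class $0\ne a\in H^*(M;\mathbb Q)$ such that*
$$\rho(H;a)\notin\operatorname{Spec}(H).$$

Thus $C^\infty$ in Theorem I cannot be replaced by any fixed $C^k$, and the bound $r\le2$ in Theorem II is optimal. In rank three, the order of differentiability that is needed grows linearly with the dimension. We do not determine its exact value.

The example uses the idea of Whitney's function [W], together with a ray in $T^3$ that resembles Katznelson's nowhere dense $\alpha\beta$-sets [Ka]. Likewise, the lattice argument of §2 is akin to the lower bound of Feng and Xiong [FX] for the box dimension of such sets.

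Only standard formal properties of Floer theory are used. They are listed in §3 and discussed in §7.

**Convention.** Hamiltonians are functions on $S^1\times M$, where $S^1=\mathbb R/\mathbb Z$, and $\omega(X_H,\cdot)=dH$. We do not normalize them, since adding a constant shifts $\rho$ and $\operatorname{Spec}$ equally. We set $q^A[z,w]=[z,w\#A]$, which lowers the action by $\omega(A)$. The invariants extend to continuous Hamiltonians and satisfy
$$|\rho(H;a)-\rho(K;a)|\le\max|H-K|,\qquad H\le K\ \Rightarrow\ \rho(H;a)\ge\rho(K;a).\tag{1.3}$$

## §2. The action functional near the periodic orbits

Give $\Omega_0(M)$ the uniform topology. The action functional descends to the covering $\widetilde\Omega_0(M)/\ker\omega\to\Omega_0(M)$, whose deck group is $\Gamma_\omega$.

**Definition 2.1.** A $C^2$ Hamiltonian $H$ is *locally exact* if this covering has a continuous section over an open neighborhood $\mathcal U$ of $\operatorname{Per}(H)$.

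**Proposition 2.2.** *A $C^2$ Hamiltonian $H$ is locally exact in each of the following cases:*

1. *$r\le2$ and $\operatorname{Spec}(H)\ne\mathbb R$;*
2. *$H$ is of class $C^k$, with $k\ge2nr+2$, near the set $\{(t,z(t))\mid z\in\operatorname{Per}(H)\}$.*

We reduce this to a statement about subsets of a torus.

**Lemma 2.3.** *Let $\ell:\mathbb R^r\to\mathbb R$ be linear and injective on $\mathbb Z^r$, with $r\geq 1$. Let $X\subset T^r$ be compact, with preimage $\widetilde X\subset\mathbb R^r$. Assume one of the following:*

1. *$r\le2$ and $\ell(\widetilde X)\ne\mathbb R$;*
2. *for some $s<1/r$, the set $\ell(\widetilde X\cap[0,1]^r)$ can be covered by $O(\epsilon^{-s})$ intervals of length $\epsilon$ as $\epsilon\to0$.*

*Then $X$ has an open neighborhood all of whose loops are null-homotopic in $T^r$.*

*Proof.* (1) If $r=1$, then $X$ misses a point of the circle. Let $r=2$. Some level line of $\ell$ misses $\widetilde X$, and so does a small disc $D$ centered at a point $y$ of that line. If $v\in\mathbb Z^2$ and $|\ell(v)|$ is small, the line meets $D+v$. Hence $y$ can be joined to $y+v$ outside $\widetilde X$.

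There are two linearly independent such $v$, because $\ell(\mathbb Z^2)$ is dense. We obtain two loops in $T^2\setminus X$ with independent homology classes. A loop in their complement has zero intersection number with both, and so is null-homotopic.

(2) Let $V_\epsilon\subset\mathbb Q^r$ be the span of the classes of loops in the open $\epsilon$-neighborhood of $X$. These subspaces decrease with $\epsilon$, so they are constant for small $\epsilon$. Suppose they contain a vector $0\ne v_0\in\mathbb Z^r$. Below, $\lesssim$ denotes an inequality up to a factor independent of $\epsilon$.

Take a cover by $N\lesssim\epsilon^{-s}$ intervals $I$ as in the hypothesis, with centers $c_I$, and set
$$S_I=\{y\in(-1,2)^r\mid\operatorname{dist}(\ell(y),I)<\|\ell\|\epsilon\}.$$
The lattice translates of these open sets cover the $\epsilon$-neighborhood of $\widetilde X$. Form a graph whose vertices are the intervals. It has an edge from $I$ to $I'$ with label $v\in\mathbb Z^r$ whenever $S_I\cap(S_{I'}+v)\neq\emptyset$. For such an edge,
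$$|v|\lesssim1,\qquad|\ell(v)+c_{I'}-c_I|\lesssim\epsilon .$$

Lift a loop in the $\epsilon$-neighborhood of $X$ and cover the lift by a chain of translates of the $S_I$. This shows that the class of the loop is the sum of the labels along a closed edge path. Every closed edge path decomposes into cycles with at most $N$ edges. Along a cycle the $c_I$ telescope, so its label sum $v$ satisfies
$$|v|\lesssim N,\qquad|\ell(v)|\lesssim N\epsilon.\tag{2.1}$$

Consequently $v_0=\sum_{i=1}^{r'}t_iv_i$, where $r'\le r$ and the $v_i$ are independent integer vectors satisfying (2.1). Apply Cramer's rule to a nonsingular $r'\times r'$ minor. The denominator is a non-zero integer, and one column of the numerator comes from the fixed vector $v_0$. Hence $|t_i|\lesssim N^{r-1}$, and
$$|\ell(v_0)|\lesssim N^r\epsilon\lesssim\epsilon^{1-rs}\longrightarrow0 .$$
This contradicts $\ell(v_0)\ne0$. $\square$

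We use Yomdin's theorem in the following form.

**Theorem 2.4 [Y].** *Let $f$ be a $C^m$ function on a neighborhood of a closed ball in $\mathbb R^d$, and let $s>d/m$. Then the values of $f$ at its critical points in the ball can be covered by $O(\epsilon^{-s})$ intervals of length $\epsilon$.*

*Proof of Proposition 2.2.* We may assume $r\ge1$. Let $F=\{z(0)\mid z\in\operatorname{Per}(H)\}$, a compact subset of $M$. Embed $M$ in a Euclidean space and let $\operatorname{pr}$ be the nearest point projection. For $p$ in a small neighborhood $U_0$ of $F$, define a contractible loop by
$$z_p(t)=\operatorname{pr}\big(\phi_H^t(p)+t(p-\phi_H^1(p))\big),\qquad0\le t\le1 .$$
For $p\in F$ this is the periodic orbit through $p$.

Pull the $\Gamma_\omega$-covering back by $p\mapsto z_p$ to a covering $\widetilde U_0\to U_0$, and let $\widetilde F$ be the preimage of $F$. The action of the capped loop $z_p$ is a continuous function $f$ on $\widetilde U_0$, and $f(\widetilde F)=\operatorname{Spec}(H)$. Identify the deck group with $\mathbb Z^r$, so that
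$$f(v\cdot\widetilde p)=f(\widetilde p)+\ell(v)$$
with $\ell:\mathbb R^r\to\mathbb R$ linear and injective on $\mathbb Z^r$.

A partition of unity gives a continuous equivariant map $\Phi_0:\widetilde U_0\to\mathbb R^r$. Choose $e\in\mathbb R^r$ with $\ell(e)=1$ and put $\widetilde\Phi=\Phi_0+(f-\ell\circ\Phi_0)e$. This map is equivariant and satisfies $\ell\circ\widetilde\Phi=f$. It descends to a map $\Phi:U_0\to T^r$, and $\widetilde U_0$ is the pull-back of $\mathbb R^r\to T^r$. Let $X=\Phi(F)$.

In case (1), $\ell(\widetilde X)=\operatorname{Spec}(H)\neq\mathbb R$. In case (2), both $z_p$ and $\dot z_p$ depend on $p$ in a $C^{k-1}$ manner near $F$. So $f$ is of class $C^{k-1}$ near $\widetilde F$. Also $df=0$ on $\widetilde F$, since periodic orbits are critical for $\mathcal A_H$. The set $\widetilde F\cap\widetilde\Phi^{-1}([0,1]^r)$ is compact and $2n/(k-1)<1/r$. Theorem 2.4 therefore gives hypothesis (2) of Lemma 2.3.

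In both cases the lemma shows that $\widetilde U_0$ is trivial over a neighborhood $U$ of $F$. Let $\mathcal U$ consist of the loops $z$ with $z(0)\in U$ that are uniformly close to $z_{z(0)}$. The inclusion $\mathcal U\to\Omega_0(M)$ is homotopic to $z\mapsto z_{z(0)}$, so the covering is trivial over $\mathcal U$. $\square$

Taking for $f$ a primitive of a closed one-form on its period covering, the same proof gives the following.

**Corollary 2.5.** *A smooth closed one-form on a closed manifold is exact in a neighborhood of its zero set.*

## §3. Filtered Floer homology

Fix a $C^2$ Hamiltonian $H$, a compatible almost complex structure $J_0$, and smooth nondegenerate Hamiltonians $H_j\to H$ in $C^2$. Let $(C_j,\partial_j)$ be the Floer complex of $H_j$. Let $h_{ij}:C_i\to C_j$ be the continuation map of the linear homotopy. These operators are defined by equations
$$\partial_\tau u+J^\tau_t\big(\partial_tu-X_{H^\tau}(u)\big)=0,\qquad u:\mathbb R\times S^1\to M.\tag{3.1}$$
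We choose the auxiliary data so that the coefficients $(J^\tau,X_{H^\tau})$ tend to $(J_0,X_H)$ in $C^1$, uniformly in $(\tau,t)$, as $i,j\to\infty$.

We use the following standard facts (see [Oh2] and [U2, §2]). Here $\delta_{ij}=\delta_{ji}\geq0$ are numbers tending to zero as $i,j\to\infty$.

**(F1)** $C_j$ is a graded free $\Lambda$-module with one generator for each contractible periodic orbit, and $\partial_j$ has degree $-1$. Its homology is identified with $QH^*(M)$. The *level* of a chain is the largest action of a capped orbit occurring in it. The number $\rho(H_j;a)$ is the infimum of the levels of the cycles representing $a$.

**(F2)** The $h_{ij}$ are $\Lambda$-linear chain maps of degree zero, compatible with these identifications. Moreover $h_{ij}h_{ji}-1=\partial_j\mathcal K+\mathcal K\partial_j$ for a map $\mathcal K$ that raises levels by at most $2\delta_{ij}$.

**(F3)** If $\widehat z'$ occurs in $\partial_j\widehat z$ or in $h_{ij}\widehat z$, then a broken solution of (3.1), possibly with sphere bubbles, connects $\widehat z$ to $\widehat z'$ compatibly with the cappings. In the first case its total energy is $\mathcal A_{H_j}(\widehat z)-\mathcal A_{H_j}(\widehat z')$. In the second it is at most $\mathcal A_{H_i}(\widehat z)-\mathcal A_{H_j}(\widehat z')+\delta_{ij}$.

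The next lemma is a familiar localization of small energy solutions (compare [He]).

**Lemma 3.1.** *Let $\mathcal U$ be an open neighborhood of $\operatorname{Per}(H)$. There is $\hbar>0$ such that the following holds for all large $i,j$. The contractible periodic orbits of $H_j$ lie in $\mathcal U$. A broken solution as in (F3) of energy less than $2\hbar$ has no bubbles, and all its loops $u(\tau,\cdot)$ lie in $\mathcal U$.*

*Proof.* The areas of non-constant holomorphic spheres are bounded below uniformly for almost complex structures near $J_0$. This excludes bubbles when $\hbar$ is small. Periodic orbits are solutions of zero energy, so it suffices to treat unbroken solutions.

Suppose the assertion fails. After translating in $\tau$, we obtain solutions $u_m$ of (3.1) through contractible loops with $u_m(0,\cdot)\notin\mathcal U$. Their energies tend to zero and their coefficients tend to $(J_0,X_H)$.

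The gradients of the $u_m$ are locally bounded. Otherwise rescaling would produce a non-constant $J_0$-holomorphic plane of zero energy. The $C^1$ bounds on the coefficients then give local $W^{2,p}$ bounds, so a subsequence converges in $C^1_{loc}$. The limit is independent of $\tau$ and hence is an element of $\operatorname{Per}(H)$. This contradicts the openness of $\mathcal U$. $\square$

## §4. Cancellation in the chain level

A *weighted module* is a graded free $\Lambda$-module with a finite homogeneous basis and a real weight $b(e)$ for each basis element $e$. The element $q^Ae$ has level $b(e)-\omega(A)$, and the level of a chain is the largest level occurring in it. In a weighted complex, the *spectral number* of a homology class is the infimum of the levels of its representatives.

Let $\varphi$ be a homogeneous $\Lambda$-linear map between weighted modules. A *term* of $\varphi$ is a triple $(e,A,e')$ such that $q^Ae'$ occurs in $\varphi(e)$. Its *drop* is
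$$b(e)-b(e')+\omega(A).$$
The term is *local* if $\omega(A)=0$.

**Definition 4.1.** For $s\le t$, the map $\varphi$ has *type* $(s,t)$ if all its terms have drop at least $s$ and all its non-local terms have drop at least $t$.

Sums preserve a given type. Drops add under composition, and a product of local terms is local. Hence
$$\text{type }(s,t)\circ\text{type }(s',t')\quad\text{has type}\quad\big(s+s',\ \min\{s+t',\,s'+t\}\big).\tag{4.1}$$

**Lemma 4.2.** *Let $C$ be a weighted complex whose differential has degree $-1$ and type $(0,\hbar)$. Then there is a weighted complex $D$ with the following properties.*

1. *Its basis is a subset of the basis of $C$, with the same weights.*
2. *Its differential has type $(\hbar/2,\hbar)$.*
3. *There are chain maps $\iota:D\to C$ and $\pi:C\to D$ of type $(0,\hbar/2)$, with $\pi\iota=1$ and $\iota\pi$ homotopic to the identity.*

*Proof.* Let $s$ be the smallest drop of a term of $\partial$. It exists by the Novikov finiteness condition, unless $\partial=0$. If $\partial=0$ or $s\ge\hbar/2$, take $D=C$.

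Otherwise let $(x,A,y)$ be a term of drop $s$. It is local, and $x\ne y$ by the parity of the degrees. Write the coefficient of $y$ in $\partial x$ as
$$c=c_0q^A(1-c'),\qquad 0\neq c_0\in\mathbb Q,$$
where $c'$ has no constant term. By homogeneity, each exponent $A'$ in $c'$ has $c_1(A')=0$. Since $A'\neq0$ in $\Gamma$, we get $\omega(A')\neq0$. The term $(x,A+A',y)$ is thus non-local, and so $\omega(A')\ge\hbar-s$. In particular $c$ is invertible by the geometric series.

Define $\sigma(y)=c^{-1}x$, and let $\sigma$ vanish on the other basis elements. Then $\sigma$ has type $(-s,\hbar-2s)$, while $\partial$ has type $(s,\hbar)$. By (4.1),
$$\sigma\partial\text{ and }\partial\sigma\text{ have type }(0,\hbar-s),\qquad\partial\sigma\partial\text{ has type }(s,\hbar).\tag{4.2}$$

Since $\sigma^2=0$ and $\sigma\partial\sigma=\sigma$, the chain map $E=\partial\sigma+\sigma\partial$ is idempotent. Its image is spanned by $x$ and $\partial x$. Let $C'$ be the span of the basis elements other than $x,y$, with coordinate inclusion $i$ and coordinate projection $p$. Put
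$$\iota=(1-E)i,\qquad\pi=p(1-E),\qquad\partial'=p(\partial-\partial\sigma\partial)i .$$

From $\sigma i=0$ and $p\sigma=0$ we get $\pi\iota=1$. Elements of $\ker E\subset\ker\sigma$ have no $y$-component, and $Ex=x$. These two facts give $\iota\pi=1-E$. Finally $\partial'=\pi\partial\iota$. So $(C',\partial')$ is a complex, and $\iota,\pi$ are homotopy inverse chain maps.

By (4.2), $\partial'$ has type $(s,\hbar)$ and $\iota,\pi$ have type $(0,\hbar/2)$. The latter type is closed under composition. Each step removes two generators, so repeating it finitely many times gives $D$. $\square$

Since $\iota$ and $\pi$ do not raise levels, $C$ and $D$ have the same spectral numbers. Running the cancellation to the end recovers the following result of [U1], [UZ].

**Lemma 4.3.** *Let $C$ be a weighted complex whose differential has degree $-1$ and does not raise levels. There are a basis $a_1,\dots,a_B$ of its homology and basis elements $e_1,\dots,e_B$ of $C$ such that the spectral number of $\sum c_\mu a_\mu$ is $\max_\mu(b(e_\mu)-\nu(c_\mu))$.*

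*Proof.* Cancel a term of smallest drop $s\ge0$ as above, now ignoring locality. The exponents in $c'$ satisfy $\omega(A')>0$, so $c$ is invertible and all drops of $\sigma$ are at least $-s$. Hence $\iota$, $\pi$ and $\partial'$ do not raise levels. Continue until the differential vanishes, and let the $e_\mu$ be the remaining generators. $\square$

## §5. Proof of the spectrality

**Theorem 5.1.** *The conclusions of Theorem I hold for every locally exact $C^2$ Hamiltonian $H$.*

*Proof.* Take $\mathcal U$ and a section as in Definition 2.1, and $\hbar$ as in Lemma 3.1. Discard finitely many $H_j$, so that the lemma applies to all $i,j$ and $\delta_{ij}<\hbar/8$.

*Step 1: preferred cappings.* Cap each orbit of $H_j$ so that it lies on the section. Use these capped orbits as the basis of $C_j$, with their actions as weights.

Consider a term $(\widehat z,A,\widehat z')$ of $\partial_j$ or $h_{ij}$ with drop less than $\hbar$. By (F3) and Lemma 3.1, it is represented by a path in $\mathcal U$. The lift of this path starts on the section and therefore ends on it. So $\omega(A)=0$. Thus $\partial_j$ has type $(0,\hbar)$ and $h_{ij}$ has type $(-\delta_{ij},\hbar)$.

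Lemma 4.2 gives complexes $D_j$ and maps $\iota_j,\pi_j$. We identify the homology of $D_j$ with $QH^*(M)$ by $\iota_j$. The chain maps
$$\psi_{ij}=\pi_jh_{ij}\iota_i:D_i\to D_j$$
respect these identifications. By (4.1), they have type $(-\delta_{ij},\hbar/2-\delta_{ij})$.

*Step 2: the ranks of the $D_j$ are bounded.* We argue as in the retraction result of [U2]. Fix $i$. By (F2), on $D_j$ we have
$$\pi_jh_{ij}h_{ji}\iota_j=1+\partial\mathcal K'+\mathcal K'\partial,\qquad\mathcal K'=\pi_j\mathcal K\iota_j .$$
The differential of $D_j$ lowers levels by at least $\hbar/2$, and $\mathcal K'$ raises them by at most $\hbar/4$. So the right side is the identity plus a map that strictly lowers levels, and it is injective. Hence $h_{ji}\iota_j:D_j\to C_i$ is injective. This gives $\operatorname{rank}D_j\le\operatorname{rank}C_i$ for all $j$.

*Step 3: passing to the limit weights.* After taking a subsequence, all $D_j$ have the same rank $N$, with bases $e^j_1,\dots,e^j_N$. We may also assume that the orbit underlying $e^j_\mu$ converges in $C^1$ to an orbit $z_\mu\in\operatorname{Per}(H)$. Give $z_\mu$ a capping $\widehat z_\mu$ on the section. By continuity of the section,
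$$b(e^j_\mu)\longrightarrow b_\mu:=\mathcal A_H(\widehat z_\mu).$$

Let $D_j^\infty$ be the complex $D_j$ with the weights $b_\mu$ in place of $b(e^j_\mu)$. This changes all levels by at most $\epsilon_j=\max_\mu|b(e^j_\mu)-b_\mu|$, which tends to zero. For large $j$, the differential of $D_j^\infty$ still lowers levels.

We claim that $\psi_{ij}:D_i^\infty\to D_j^\infty$ does not raise levels when $i,j$ are large. A non-local term has new drop at least
$$\hbar/2-\delta_{ij}-\epsilon_i-\epsilon_j>0 .$$
The new drop of a local term is one of the finitely many numbers $b_\mu-b_{\mu'}$, and it is at least $-\delta_{ij}-\epsilon_i-\epsilon_j$. For large $i,j$ this forces it to be non-negative. The claim follows.

*Step 4: conclusion.* Let $\rho_j^\infty(a)$ be the spectral number of $a$ in $D_j^\infty$. Apply the claim to both $\psi_{ij}$ and $\psi_{ji}$. It gives $\rho^\infty_i(a)=\rho^\infty_j(a)$ for all $a$ and all $i,j$ beyond a fixed index. On the other hand,
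$$|\rho_j^\infty(a)-\rho(H_j;a)|\le\epsilon_j,\qquad\rho(H_j;a)\to\rho(H;a).$$
Hence $\rho(H;a)=\rho_j^\infty(a)$ for one fixed large $j$ and all $a$.

Lemma 4.3, applied to $D_j^\infty$, now gives (1.2) after relabeling. Each number $\mathcal A_H(\widehat z_\mu)-\nu(c_\mu)$ with $c_\mu\ne0$ is the action of $z_\mu$ with another capping. So (1.1) follows. $\square$

*Proof of Theorems I and II.* Combine Theorem 5.1 with Proposition 2.2. In the remaining case, $r\le2$ and $\operatorname{Spec}(H)=\mathbb R$, statement (1.1) is trivial. $\square$

## §6. Failure of the spectrality in finite differentiability

### 6.1. Overview of the construction

We construct Hamiltonians depending on a parameter $s\in[0,s_0]$. For $s>0$ they are smooth near their periodic orbits, and their spectrum is independent of $s$. A spectral invariant is then constant in $s$. As $s\to0$, the critical point that realizes it escapes to infinity in $\widetilde\Omega_0(M)$ along a ray of constant action. At $s=0$ no critical point remains on that level.

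Let $P$ be a quartic surface with its integral Kähler form. Perturb this form by $t_1\beta_1+t_2\beta_2$, where $\beta_1,\beta_2$ are closed integral two-forms and the three cohomology classes are independent. Take $t_1,t_2$ small, with $1,t_1,t_2$ rationally independent. Then $P$ is simply connected, $c_1(P)=0$, and $\Gamma_\omega$ has rank three.

Choose a linear map $\ell:\mathbb R^3\to\mathbb R$ that takes $\mathbb Z^3$ isomorphically onto $\Gamma_\omega$. Fix $k\geq 2$.

### 6.2. A ray and a function of Whitney type

The plane $\Pi=\ker\ell$ injects into $T^3$.

**Lemma 6.1.** *There is a smooth embedded ray $\theta(\tau)$ in $\Pi$, starting at $0$, none of whose limit points in $T^3$ as $\tau\to\infty$ lies in the image of $\Pi$.*

*Proof.* Let $D\subset\Pi$ be a closed smooth disc. A sufficiently thin normal thickening of $D$ embeds in $T^3$ as a closed box. The preimage of this box in $\Pi$ is a locally finite union of disjoint translates of $D$.

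We choose such discs $D_j$ and boxes $B_j$ inductively, with two requirements. First, $D_j$ contains the ball of radius $j$ about $0$ in its interior. Second, the preimage $X_j\subset\Pi$ of $B_1\cup\dots\cup B_j$ is a locally finite union of disjoint closed smooth discs of bounded diameter.

Given $X_j$, push a very large circle off the finitely many discs that it meets. Let $D_{j+1}$ be the disc it bounds. Choose $B_{j+1}$ so thin that its lateral boundary misses the compact set $B_1\cup\dots\cup B_j$. Then each old disc is contained in a new disc or is disjoint from all new discs. This completes the induction.

The open sets $O_j=\Pi\setminus X_j$ are non-empty, connected and decreasing. Choose $o_j\in O_j$. Join $0$ to $o_1$, and join $o_j$ to $o_{j+1}$ inside $O_j$, by polygonal paths. The resulting ray is proper. Erasing its loops and rounding its corners gives a smooth embedded ray that eventually stays in each $O_j$. Its limit points avoid the interiors of all the $B_j$, and these interiors cover the image of $\Pi$. $\square$

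**Lemma 6.2.** *For any bounded countable set of real numbers, there is a $C^k$ function $G$ on $T^{k+1}$ that takes each of these values on some non-empty open set.*

*Proof.* After an affine change, list the numbers as $\gamma_0,\gamma_1,\ldots\in[0,1)$. Put $d=k+1$ and choose $0<\sigma<1/2$ with $2^{-d}\sigma^{-k}<1$.

Place $2^d+1$ disjoint closed cubes inside the open unit cube. Of these, $2^d$ are *children* of side $\sigma$, labeled $0,\dots,2^d-1$. The last one is a small *spare* cube. Repeating this pattern inside the children gives cubes of generation $i$. They have side $\sigma^i$ and are addressed by $i$ digits in base $2^d$.

Choose smooth functions $\varphi,\varphi^*$ with disjoint compact supports in the open unit cube. We require that $\varphi$ equal the label on each child, and that $\varphi^*$ equal $1$ on the spare cube and $0$ on the children. Write $\varphi_I,\varphi_I^*$ for their rescaled copies in a cube $I$.

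Let $\gamma_i'$ be $\gamma_i$ truncated to $i$ digits, and let $I_i$ be the cube addressed by those digits. Set
$$G=\sum_{i\ge0}\Big(2^{-d(i+1)}\sum_{I\text{ of generation }i}\varphi_I+(\gamma_i-\gamma_i')\,\varphi^*_{I_i}\Big).$$
The $i$-th summand has $C^k$ norm $O\big((2^{-d}\sigma^{-k})^i\big)$, so $G$ is of class $C^k$. It vanishes near the boundary of the unit cube, and it equals $\gamma_i$ on the spare cube of $I_i$. $\square$

Put $N=T^3\times(T^{k+1})^8$ and $\widetilde N=\mathbb R^3\times(T^{k+1})^8$, with points $\xi=(\theta,z_1,\dots,z_8)$. Parametrize the ray of Lemma 6.1 by $\tau\in[-6,\infty)$.

**Proposition 6.3.** *There are a $C^k$ function $g$ on $\widetilde N$ and a smooth curve $c(\tau)=(\theta(\tau),z(\tau))$ in $\widetilde N$ with the following properties. Here $Z\subset N$ is the set of limit points of the projection of $c$ as $\tau\to\infty$.*

1. *$g(\theta+v,z)=g(\theta,z)+\ell(v)$ for all $v\in\mathbb Z^3$.*
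2. *$g$ vanishes in a neighborhood of the curve.*
3. *$g$ takes no value in $\Gamma_\omega$ on the preimage of $Z$.*
4. *The curve projects to a proper embedding into $N\setminus Z$.*

*Proof.* Cover $T^3$ by the images of eight open cubes $U_j\subset\mathbb R^3$ of side less than one. Take a subordinate partition of unity $\chi_j$. For $\theta$ over the image of $U_j$, let $v_j(\theta)\in\mathbb Z^3$ be the locally constant vector with $\theta-v_j(\theta)\in U_j$.

For $\theta\in\Pi$, the numbers $\ell(v_j(\theta))=-\ell(\theta-v_j(\theta))$ form a bounded countable set. Take $G$ for this set from Lemma 6.2, and put
$$g(\theta,z)=\sum_{j=1}^8\chi_j(\theta)\big(\ell(v_j(\theta))-G(z_j)\big).$$
Then (1) holds.

The parameters $\tau$ with $\theta(\tau)$ over $\operatorname{supp}\chi_j$ split, according to the value of $v_j$, into a locally finite family of disjoint closed sets. On each of them, let $z_j(\tau)$ be a fixed point near which $G\equiv\ell(v_j)$. Extend $z_j$ smoothly to all $\tau$. Every summand of $g$ then vanishes near the curve, which is (2).

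A point over $Z$ is a limit $(\theta_\infty,z_\infty)=\lim(\theta(\tau_i)-v_i,z(\tau_i))$, with $v_i\in\mathbb Z^3$ and $\tau_i\to\infty$. By (1) and (2),
$$g(\theta_\infty,z_\infty)=-\lim\ell(v_i)=\ell(\theta_\infty).$$
By Lemma 6.1, $\theta_\infty\notin\Pi+\mathbb Z^3$. This means $\ell(\theta_\infty)\notin\Gamma_\omega$, which proves (3).

The projected curve is an injective immersion because its $\theta$-component is one. It misses $Z$ by (2) and (3). This gives (4). $\square$

### 6.3. A family of nondegenerate orbits with monodromy

Choose a Morse function $\kappa\geq0$ on $P$ that vanishes at exactly one point $p_0$. Take it so small that $p_0$ is a nondegenerate periodic orbit and $\rho(2\kappa;1)=0$.

**Lemma 6.4.** *There are smooth families of Hamiltonians $K_\theta$ on $P$ and of nondegenerate periodic orbits $p_\theta$ of $K_\theta$, for $\theta\in T^3$, with $K_\theta=\kappa$ and $p_\theta\equiv p_0$ for $\theta$ near $0$. Continue the constant capping from $\theta=0$ over $\mathbb R^3$. Then the action $f(\theta)$ of $p_\theta$ satisfies*
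$$f(\theta+v)=f(\theta)+\ell(v)\quad(v\in\mathbb Z^3),\qquad f=0\text{ near }0 .$$

*Proof.* Represent the three basis periods by smooth maps $\sigma_i:[0,1]^2\to P$ that equal $p_0$ near the boundary. Let $p_\theta$ be the concatenation of the three loops $\sigma_i(\theta_i,\cdot)$.

Since $c_1=0$, each $\sigma_i^*TP$ has a symplectic trivialization that is standard near the boundary. We obtain symplectic isomorphisms $\Psi_{\theta,t}:T_{p_0}P\to T_{p_\theta(t)}P$, smooth on $T^3\times S^1$. They equal the identity when $t=0$ and when $\theta$ is near $0$.

Let $S$ be the linearization of $X_\kappa$ at $p_0$. We require that $p_\theta$ be an orbit of $K_\theta$ with linearized flow $\Psi_{\theta,t}e^{tS}$. In a Darboux chart this prescribes
$$X_{K_\theta}=\dot p_\theta,\qquad DX_{K_\theta}=\dot\Psi\Psi^{-1}+\Psi S\Psi^{-1}\qquad\text{at }p_\theta(t).$$
These are affine conditions on the two-jet of $K_\theta(t,\cdot)$, periodic in $t$. They are locally solvable by quadratic polynomials, and $\kappa$ solves them for $\theta$ near $0$. A partition of unity in $(\theta,t)$ gives $K_\theta$.

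The linearized return map is $e^S$, so $p_\theta$ is nondegenerate. When $\theta_i$ increases by one, the capping changes by the sphere $\sigma_i$. Orienting the spheres suitably gives the formula for $f$. $\square$

Embed $P$ in a Euclidean space and put $R_\theta(t,p)=|p-p_\theta(t)|^2$. This function vanishes to second order along $p_\theta$. So $p_\theta$ is also an orbit of $K_\theta-\mu uR_\theta$, with the same action $f(\theta)$.

Choose $\mu>0$ so small that this orbit is nondegenerate for all $|u|\le3$ and all $\theta$, and that
$$3\mu|p-p_0|^2\le\kappa(p)\qquad\text{on }P.\tag{6.1}$$
By nondegeneracy, the *other* periodic orbits $p$ of these Hamiltonians form a compact family. Hence there is $c_*>0$ such that all of them satisfy
$$\mu\int_0^1R_\theta(t,p(t))\,dt\ge c_*.\tag{6.2}$$

### 6.4. Definition of the Hamiltonians

Choose a tubular neighborhood $V\subset N\setminus Z$ of the part $\tau>-5$ of the projected curve $c$. Give it coordinates $(\tau,w)$ with $|w|<2$, in which the curve is $\{w=0\}$. We regard $V$ as lifted to $\widetilde N$ along $c$. Put
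$$V_0=\{\tau<1\},\qquad V_1=\{\tau\ge-3,\ |w|\le1\}.$$
After reparametrizing the ray and shrinking the tube, we may assume three things:

- $g=0$ on $V$;
- $K_\theta=\kappa$, $p_\theta\equiv p_0$ and $f=0$ on $V_0$;
- $Z\cup V_1$ is closed.

Let $b\ge0$ be a smooth function on $N$ with zero set $Z\cup V_1$. Let $\varrho:V\to[0,1]$ be smooth, equal to $1$ on $V_1$, and supported in $\{\tau\ge-4,\ |w|\le3/2\}$.

We next choose a function $\alpha(\tau)$ with $0<\alpha\le1/2$, $\alpha'<0$ and $\alpha\to0$. It must decay so fast that
$$e=\varrho\,\alpha\,(1-|w|^2)-b,\qquad Q=\varrho\,\alpha\,|w|^2+b$$
are smooth on $N$, the terms containing $\varrho$ being extended by zero. To obtain it, take $\alpha=\sum\epsilon_j\alpha_j$, where $\alpha_j'<0$ for $\tau<j$ and $\alpha_j=0$ for $\tau\ge j$. Each summand contributes functions of compact support in $V$. So the series converge in $C^\infty(N)$ if the $\epsilon_j>0$ are small enough.

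We have $e\le1/2$ and $Q\geq0$. Moreover $e=Q=0$ on $Z$, and
$$\{e\ge0\}\subset Z\cup\{\tau\ge-4,\ |w|\le1\}.\tag{6.3}$$

Let $\beta:N\to[0,1]$ be a smooth function with these properties:

- it equals $1$ outside a compact subset of $\{\tau<-1\}\subset V$;
- it vanishes near $\{-4\le\tau\le-2,\ |w|\le1\}$;
- on $V_1$ it is a non-decreasing function of $\tau$ alone.

Let $N_0$ be the interior of $\{\beta=0\}$. Put $s_0=\alpha(0)$ and $e_s=e-s\beta$ for $0\le s\le s_0$.

Choose a cut-off function $\chi(u)$ equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. Choose a smooth odd function $\zeta(u)$ that vanishes on $[-\frac12,\frac12]$ and has $\zeta'>0$ elsewhere. For $|u|\le3$ define
$$F_s(u,\xi)=f+\chi(u)(g-f)+C\zeta(u)+c_*\big(u^3-u\chi(u)e_s(\xi)+Q(\xi)\big),$$
$$H_s=K_\theta(t,p)-\mu uR_\theta(t,p)+f(\theta)-F_s(u,\xi).\tag{6.4}$$
Since $g-f$ is $\mathbb Z^3$-periodic, $H_s$ is well defined for $\xi\in N$. Take the constant $C$ so large that, for all $s$,
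$$\partial_uF_s>0\quad\text{for }1\le|u|\le3,\qquad H_s\le-1\quad\text{for }u=3.\tag{6.5}$$

Put $x=(u,\xi)\in T^m:=(\mathbb R/8\mathbb Z)\times N$, so that $m=8k+12$. For $2\le|u|\le3$, the function $H_s$ is smooth and independent of $s$. Extend it over the rest of the $u$-circle with the same two properties. We regard $H_s$ as a $C^k$ Hamiltonian, independent of $y$, on
$$M=P\times T^m_x\times T^m_y,\qquad\omega=\omega_P+\sum dx_i\wedge dy_i .$$

Set
$$W=[-2,2]\times(N\setminus N_0),\qquad\Sigma=\{0\}\times\big(Z\cup\{\tau\ge0,\ w=0\}\big).$$
Then $\Sigma$ is a compact subset of the interior of $W$. Over $T^m\setminus W$, the Hamiltonian $H_s$ is smooth and independent of $s$.

### 6.5. The periodic orbits

Along the flow, $x$ is constant and $\dot y=-\partial_xH_s$. So a contractible periodic orbit is given by a point $x$, an arbitrary $y(0)$, and a periodic orbit $p(t)$ of $H_s(\cdot,\cdot,x)$ on $P$ such that
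$$\int_0^1\partial_xH_s(t,p(t),x)\,dt=0.\tag{6.6}$$
Its action is the action of $p(t)$. We say that the orbit lies *over* $x$.

**Lemma 6.5.** *For $0<s\le s_0$, the periodic orbits over $W$ lie over the single point*
$$x_s=(u=0,\ \tau=\alpha^{-1}(s),\ w=0)\in\Sigma,$$
*and their actions lie in $\Gamma_\omega$. For $s=0$ they lie over $\{0\}\times Z$, and none of their actions lies in $\Gamma_\omega$.*

*Proof.* The $u$-component of (6.6) is
$$\mu\int_0^1R_\theta(t,p(t))\,dt+\partial_uF_s=0.$$
On $W$ we have $\partial_uF_s\ge-c_*/2$, by (6.5) and $e_s\le1/2$. Hence (6.2) forces $p=p_\theta$. This orbit has action $F_s(x)$, and (6.6) becomes $dF_s(x)=0$.

Since $\partial_uF_s>0$ for $|u|\ge1/2$, we have $|u|<1/2$. In this range
$$F_s=g+c_*(u^3-ue_s+Q),$$
and the $u$-equation is $3u^2=e_s(\xi)$. In particular $e\ge0$. By (6.3) and $\xi\notin N_0$, the point $\xi$ lies in $Z$ or in $V_1$.

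On $Z$ we have $e_s=-s$. So $\xi\in Z$ requires $s=0$ and $u=0$. The action is then a value of $g$ over $Z$, which is not in $\Gamma_\omega$ by Proposition 6.3.

On $V_1$ we have
$$F_s/c_*=u^3-u\big(\alpha(\tau)-s\beta(\tau)\big)+(1+u)\,\alpha(\tau)|w|^2 .$$
The $w$-equation gives $w=0$. The $\tau$-equation then gives $u=0$, because $\alpha'-s\beta'<0$. Finally the $u$-equation gives $\alpha(\tau)=s\beta(\tau)$. This has no solution for $s=0$. For $0<s\le\alpha(0)$ its only solution is $\tau=\alpha^{-1}(s)\geq0$, and $F_s=0$ there. $\square$

### 6.6. The linking property

Let $a_T\in H^*(T^{2m})$ be Poincaré dual to $(u\text{-circle})\times T^m_y$, and put $a=1\otimes a_T$. Let $T'\subset T^m$ be a closed curve homotopic to the $u$-circle. Let $T''\subset T^m$ be the graph of a continuous real function $u=u(\xi)$.

For a Hamiltonian $H(t,p,x)$, put
$$h^-(x)=\min_{t,p}H,\qquad h^+(x)=\max_{t,p}(H-2\kappa).$$

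**Lemma 6.6.** *We have $\ \min_{T''}(-h^+)\le\rho(H;a)\le\max_{T'}(-h^-)$.*

*Proof.* First work on $T^{2m}$ with a smooth function $h(x)$. For every $\lambda>0$, the contractible orbits of $\lambda h$ are the critical points of $h$. By spectrality and Sard's theorem, the continuous function $\rho(\lambda h;a_T)/\lambda$ is constant. Letting $\lambda\to0$ identifies it with the Morse theoretic mini-max value of $-h$ over the cycles dual to $a_T$.

One such cycle is $T'\times T^m_y$, and every such cycle meets $T''\times\{0\}$. Hence
$$\min_{T''}(-h)\le\rho(h;a_T)\le\max_{T'}(-h).$$
By (1.3), this extends to continuous $h$.

For split Hamiltonians on $M$, the Floer complex is the tensor product of those of the factors. This gives the product formula [EP, Theorem 5.1],
$$\rho(K\oplus h;1\otimes a_T)=\rho(K;1)+\rho(h;a_T).$$
Now use $h^-\le H\le2\kappa+h^+$, monotonicity, and $\rho(0;1)=\rho(2\kappa;1)=0$. $\square$

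**Lemma 6.7.** *We can add to all $H_s$ one smooth function of $x$, supported outside $W$, and choose $T',T''$ so that the following holds for $H=H_{s_0}$:*
$$h^-\ge0\ \text{ on }T',\qquad h^+<0\ \text{ on }T''\setminus\{x_{s_0}\},\qquad h^+(x_{s_0})=0 .$$

*Proof.* Write $F=F_{s_0}$ and $\varepsilon=e_{s_0}$. For $\xi\in V_0$ and $|u|\le3$ we have $H=\kappa-\mu u|p-p_0|^2-F$. So (6.1) gives
$$h^-=h^+=-F,\qquad F=C\zeta(u)+c_*(u^3-u\chi\varepsilon+Q).\tag{6.7}$$

*Choice of $T''$.* The set $\{\varepsilon\ge0\}$ is a compact subset of $V_0$. Choose a continuous function $u(\xi)\le3$ that equals $-\varepsilon/2$ on this set, is positive off this set, and equals $3$ outside $V_0$. Let $T''$ be its graph.

Where $\varepsilon\ge0$, on the graph we have
$$F=c_*(\varepsilon^2/2-\varepsilon^3/8+Q)\geq0 .$$
This vanishes only if $\varepsilon=Q=0$, that is, at $x_{s_0}$. Over the rest of $V_0$ we have $u>0>\varepsilon$, so $F>0$. Outside $V_0$ we have $h^+\le-1$ by (6.5). This proves the assertions on $h^+$.

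*Choice of $T'$.* We take the following loop in $\{w=0\}$.

1. At $\tau=0$, let $u$ run from $-3$ to $0$.
2. At $u=0$, let $\tau$ run from $0$ to $-5/2$.
3. At $\tau=-5/2$, let $u$ run from $0$ to a small $u_1>0$ with $u_1^2\le\alpha(-5/2)$.
4. Continue in $u$ from $u_1$ to $5\equiv-3$, and then let $\tau$ return to $0$.

By (6.7), $F\le0$ on the first three pieces, so $h^-\geq0$ there. The last piece is disjoint from $W$, because the point $(\tau,w)=(-5/2,0)$ lies in $N_0$. It is also disjoint from $T''$, because $-1/4\le u(\xi)\le3$ everywhere and $u(\xi)<0$ at that point.

Add a large non-negative bump function along the last piece, supported away from $W\cup T''$. Then $h^-\ge0$ on all of $T'$. $\square$

### 6.7. Proof of Theorem III

Make the modification of Lemma 6.7. It does not affect Lemma 6.5.

There are no periodic orbits over $\partial W$. So the orbits over $T^m\setminus W$ form a compact set. This set is independent of $s$, and $H_s$ is smooth near it. Let $\mathcal S$ be the set of actions of these orbits. By Sard's theorem, applied to the finite dimensional function in the proof of Proposition 2.2, $\mathcal S$ has measure zero.

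Choose a smooth function $\psi:T^m\to[0,1]$, equal to $1$ near $\Sigma$ and supported in the interior of $W$. Put
$$H_s'=H_s-\eta\psi,\qquad\eta>0,\quad\eta\notin\mathcal S .$$
By Lemma 6.5, no $H_s$ has a periodic orbit over the compact set $\operatorname{supp}d\psi$. So for small $\eta$, the Hamiltonians $H_s'$ and $H_s$ have the same periodic orbits for all $s\in[0,s_0]$. The actions of the orbits over $\Sigma$ are raised by $\eta$, and the others are unchanged. Lemma 6.5 therefore gives
$$\operatorname{Spec}(H'_s)\subset\mathcal S\cup(\eta+\Gamma_\omega)\quad\text{for }0<s\le s_0,\qquad\eta\notin\operatorname{Spec}(H_0').\tag{6.8}$$

By Lemma 6.7, the function $h^-$ of $H'_{s_0}$ is at least $-\eta$ on $T'$. Its function $h^+$ is at most $-\eta$ on $T''$ when $\eta$ is small. Indeed, $\psi=1$ near $x_{s_0}$, and away from that point we use the strict inequality and compactness. Lemma 6.6 now yields
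$$\rho(H'_{s_0};a)=\eta .$$

For $s>0$, the Hamiltonian $H_s'$ is smooth near all its periodic orbits, because $g$ vanishes on $V$. By Proposition 2.2(2) and Theorem 5.1, $\rho(H_s';a)\in\operatorname{Spec}(H_s')$. By (6.8), the continuous function $s\mapsto\rho(H_s';a)$ maps $(0,s_0]$ into a set of measure zero. So it is constant. Letting $s\to0$ in (1.3), we conclude that
$$\rho(H_0';a)=\eta\notin\operatorname{Spec}(H_0').$$
Since $2m=16k+24$, this proves Theorem III. $\square$

## §7. Remarks on the transversality

The proofs of Theorems I and II use Floer theory only through (1.3) and (F1)–(F3). No moduli space of the degenerate Hamiltonian $H$ is ever counted.

On semi-positive manifolds these properties hold for generic data [HS], and such data can be chosen as close to $(J_0,H)$ as §3 requires. In general, the Floer complexes, and with them the invariants $\rho$, are defined by virtual techniques [FO], [LT], [BX]. Property (F3) then expresses the fact that an empty compactified moduli space contributes zero (see [U2, §2]). Lemma 3.1 concerns actual solutions of (3.1), so it does not depend on the abstract perturbations.

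The field $\mathbb Q$ may be replaced in §§3–5 by any field over which (F1)–(F3) hold. Lemma 4.2 does use division, and we make no claim for integer coefficients.

The manifolds in Theorem III have $c_1=0$. For a product almost complex structure that is generic on $P$, they contain no non-constant holomorphic spheres. The counterexample, including the product formula used in Lemma 6.6, therefore requires only classical transversality.
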